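\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\ra}{\rightarrow}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[No rational surfaces of index four]{There are no rational surfaces of index four over any number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the indices of geometrically rational surfaces over a number field: whatever the field, they are $1$, $2$, $3$ and $6$. After the work of Creutz and Viray on quartic del Pezzo surfaces, the missing case was that of a conic bundle over a conic. We settle it by proving that, for a conic bundle over a curve of any genus, the canonical class of the base is the image of a zero-cycle. The result is unconditional in every genus.
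\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $X$ be a smooth, projective, geometrically integral variety over a field $k$ of characteristic zero. Its \emph{index} is the greatest common divisor of the degrees of its closed points. Chern classes provide zero-cycles over any field, so the index of a curve of genus $g$ divides $2g-2$, and the index of a surface divides $c_1^2 + c_2 = 12\chi(\OO_X)$. Given a geometric class of varieties, one would like to know which of the indices allowed by geometry really occur over a number field.

\medskip\noindent
We consider this problem for geometrically rational surfaces. Such a surface is birational either to a del Pezzo surface or to a conic bundle over a conic \cite{Iskovskikh}, and it follows that its index is $1$, $2$, $3$, $4$ or $6$. Each value occurs over some field. Over a number field the doubtful one is $4$. It is easily excluded for del Pezzo surfaces of degree other than four, and Creutz and Viray \cite{CV} excluded it in degree four, by proving that a smooth intersection of two quadrics of dimension at least two over a number field has index dividing $2$.

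This leaves the conic bundles over a conic without rational points. They form infinitely many families, since the number of singular fibres is unbounded. The local-global principle for zero-cycles on conic bundles has been studied by Salberger, Colliot-Th\'el\`ene, Frossard, van Hamel and Wittenberg \cite{Salberger}, \cite{CT}, \cite{Frossard}, \cite{vH}, \cite{Wittenberg}: when the Jacobian of the base has finite Shafarevich-Tate group, the Brauer-Manin obstruction is the only one. Those theorems do not tell us whether cycles of degree $2$ exist locally, nor whether they are obstructed, and as far as we know the general bound has remained $4$.

\medskip\noindent
It turns out that the cycle of degree $2$ always exists, for a reason which applies to a base curve of any genus.

\begin{thm}\label{T1}
Let $C$ be a smooth, projective, geometrically integral curve over a number field $k$. Let $A$ be a quaternion algebra over $k(C)$, and let $\Delta$ be the set of closed points at which it ramifies. There is a nonzero rational differential $\omega$ on $C$, with a simple pole at each point of $\Delta$, such that $A(x) = 0$ in $\Br(k(x))$ for every closed point $x \notin \Delta$ at which $\omega$ has odd order.
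\end{thm}

\noindent
By a \emph{conic bundle} we mean a morphism $\pi: X \ra C$ from a smooth projective surface whose generic fibre is a smooth conic. In geometric terms:

\begin{cor}\label{C2}
Let $\pi: X \ra C$ be a conic bundle over a curve of genus $g$ over a number field. There is a zero-cycle $z$ on $X$ such that $\pi_* z$ is a canonical divisor. In particular the index of $X$ divides $2g-2$.
\end{cor}

\noindent
Note that no hypothesis is made on the Shafarevich-Tate group. Taking $g=0$ and adding what is known about del Pezzo surfaces, we obtain the solution of our problem.

\begin{thm}\label{T3}
Let $k$ be any number field. The indices of smooth, projective, geometrically rational surfaces over $k$ are exactly $1$, $2$, $3$ and $6$.
\end{thm}

\noindent
A surface of negative Kodaira dimension which is not geometrically rational is a conic bundle over the image of its Albanese map, a curve of genus $1 - \chi(\OO_X)$. So for all surfaces of negative Kodaira dimension the bound given by Noether's formula can be halved:

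\begin{cor}\label{C4}
The index of a smooth, projective, geometrically integral surface $X$ of negative Kodaira dimension over a number field divides $6\chi(\OO_X)$.
\end{cor}

\noindent
Section 2 studies the differentials of Theorem \ref{T1} over a local field. Its main point is that their residues satisfy certain relations in the Witt group. In Section 3 these relations identify the global obstruction with the sum of the local invariants of a single Brauer class, so that it vanishes by reciprocity. The proof then ends with a strong approximation argument of the kind introduced in \cite{Salberger} and adapted to higher genus in \cite{CT} and \cite{Wittenberg}. The overall plan (local existence, reciprocity, approximation) is also that of \cite{CV}. Section 4 discusses the limits of the results.

\section{Admissible differentials}
\noindent
In this section $C$ is a smooth, projective, geometrically integral curve over a field $K$ of characteristic zero. We fix a finite set $\Delta$ of closed points, also regarded as a reduced divisor, and put $U = C \setminus \Delta$ and $K[\Delta] = \prod_{P \in \Delta} K(P)$. We fix $a, b \in K(C)^\times$ such that
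\begin{itemize}
\item at each point of $\Delta$, the function $a$ is a unit and $b$ is a uniformizer;
\item the quaternion class $A = (a,b)$ lies in $\Br(U)$.
\end{itemize}
These conditions are preserved by extension of $K$. Let $\rho: D \ra C$ be the normalization of $C$ in $K(C)[y]/(y^2-a)$. The curve $D$ is smooth and projective, but we allow it to be disconnected.

\medskip\noindent
A closed point $x \in U$ is \emph{split} if $A(x) = 0$. Let $\ZZ \subset \Div(U)$ be the subgroup generated by the split points and by $2\Div(U)$. A \emph{$\Delta$-differential} is a nonzero rational differential $\omega$ with a simple pole at each point of $\Delta$; it has a residue $\res \omega \in K[\Delta]^\times$. We call it \emph{admissible} if $\dv \omega + \Delta \in \ZZ$. Put
\[ G = \{ \res \omega : \omega \text{ admissible} \}, \qquad
H = \{ u|_\Delta : u \in K(C)^\times, \ \dv u \in \ZZ \}. \]
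Thus $G$ is a subset and $H$ a subgroup of $K[\Delta]^\times$. (When $\Delta$ is empty, $K[\Delta]^\times$ is the trivial group.)

\begin{prop}\label{P5}
a) Let $L/K$ be finite, and let $x \in U(L)$ lie over the closed point $x_0$. If $A(x) = 0$, then $[L:K(x_0)]\,x_0 \in \ZZ$. In particular $\rho_* \Div(\rho^{-1}U) \subset \ZZ$. \\
b) The set $G$ is empty or a coset of $H$, and $H$ contains the norms of all units of $K[\Delta][y]/(y^2-a)$. \\
c) Let $E$ be a nonzero effective divisor on $U$ and let $r \in G$. For all large $m$ there is a nonzero section of $\Omega_C(\Delta + 2mE)$ with residue $r$ whose divisor of zeros is a sum of distinct split points.
\end{prop}

\noindent
Proof: a) If $[L:K(x_0)]$ is odd then $x_0$ is split, and if it is even there is nothing to prove. For the last assertion, $\rho^*A$ vanishes at the generic points of the regular scheme $\rho^{-1}U$, hence everywhere on it.

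b) The first statement follows from the definitions. The algebra $K[\Delta][y]/(y^2-a)$ is the ring of functions on $\rho^{-1}\Delta$. Any of its units is the restriction of an invertible rational function $w$ on $D$, and the norm $Nw$ has divisor $\rho_* \dv w \in \ZZ$.

c) Let $\omega$ be admissible with residue $r$. Since $\rho_*\rho^* = 2$, we can write
\[ \dv \omega + \Delta = x_1 + \dots + x_s + \rho_* z, \]
with the $x_i$ distinct and split and $z \in \Div(\rho^{-1}U)$. Let $V$ be the affine space of sections $w$ of $\OO_D(z + m\rho^*E)$ which are equal to $1$ on $\rho^{-1}\Delta$. For large $m$, Riemann-Roch shows that $V$ is nonempty and that vanishing on a given geometric divisor of degree $j \leq 2$ in $\rho^{-1}U$ is a condition of codimension $j$ on $V$. Let $\iota$ be the involution of $D$ over $C$. The divisors $2p$ and $p + \iota p$ move in one-parameter families, so a general $w$ vanishes on none of them, and at no point above any $x_i$. As $K$ is infinite we may take such a $w$ in $V(K)$. Let $y$ be its divisor of zeros. Then $\rho_* y$ is reduced and disjoint from $\Delta$ and the $x_i$, and its points are split by a). The differential $N(w)\omega$ has residue $r$ and divisor $\sum x_i + \rho_*y - \Delta - 2mE$, as required.

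\medskip\noindent
We shall need some facts about the Witt group $W(K)$. Let $I^2K \subset W(K)$ be the subgroup of forms of even rank and trivial signed discriminant. The Clifford invariant is a homomorphism $c: I^2K \ra \Br(K)[2]$ which sends any scalar multiple of the norm form of a quaternion algebra to the class of that algebra. For $L/K$ finite, the trace induces $\Tr_{L/K}: W(L) \ra W(K)$. This map carries $I^2L$ into $I^2K$, where it corresponds under $c$ to corestriction \cite{Arason}.

Let $\varphi$ be a nondegenerate quadratic form over $K(C)$ and $\omega$ a nonzero differential. At a closed point $x$ with uniformizer $t$, write $\omega = w\, dt/t$ and $w\varphi \cong \varphi_0 \perp t\varphi_1$, where $\varphi_0$ and $\varphi_1$ are diagonal with unit entries. The reduction of $\varphi_0$ is a class $\Res_x(\varphi,\omega) \in W(K(x))$. It is independent of the choices and may be computed over the completion of $K(C)$ at $x$. The residue theorem of Geyer, Harder, Knebusch and Scharlau \cite{GHKS} says that
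\begin{equation}\label{residue}
\sum_{x \in C} \Tr_{K(x)/K} \Res_x(\varphi,\omega) = 0 \quad \text{in } W(K).
\end{equation}
Finally, for $\Delta' \subset \Delta$ and $r \in K[\Delta]^\times$, put
\[ \theta(\Delta', r) = \sum_{P \in \Delta'} \Tr_{K(P)/K} \langle r_P, \, -r_P\, a(P) \rangle \ \in W(K). \]
Everything else in the paper depends on the following result.

\begin{prop}\label{P6}
Let $K$ be a local field of characteristic zero. \\
a) Admissible differentials exist. \\
b) Let $\Delta' \subset \Delta$ be a subset such that
\begin{equation}\label{orth}
\sum_{P \in \Delta'} \inv_{K(P)} (u_P, a(P)) = 0 \quad \text{for all } u \in H.
\end{equation}
Then $\theta(\Delta', r) = 0$ for all $r \in G$.
\end{prop}

\noindent
Proof: Both statements are trivial over $\mathbb C$.

\medskip\noindent
Case 1: $K$ is $p$-adic. For $\alpha \in \Br(U)$ write $[\alpha, \sum n_x x] = \sum n_x \inv_{K(x)} \alpha(x)$, and recall that corestriction of local fields preserves invariants. By Lichtenbaum's duality theorem \cite{Lichtenbaum}, this pairing identifies the Brauer group of a smooth projective curve over $K$ with the group of characters of finite order of its Picard group. (For a curve such as $D$, apply the theorem to each component over its field of constants.)

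Say that $\alpha \in \Br(U)$ is \emph{of type $\Delta'$} if its residue is the quadratic character of $a(P)$ at each $P \in \Delta'$, and is trivial at the other points of $\Delta$. Let $\alpha$ be of type $\Delta'$, with $[\alpha, \ZZ] = 0$. We make two observations.

First, \emph{$\alpha$ is the class of a quaternion algebra $(a,h)$}. Indeed the residues of $\alpha$ die on $D$, so $\rho^*\alpha \in \Br(D)$. By Proposition \ref{P5}a) this class pairs trivially with all divisors on $\rho^{-1}U$, hence with $\Pic(D)$, and so it is zero. Thus $\alpha$ is split by $K(C)(\sqrt a)$.

Second, \emph{if $\alpha$ is unramified at $P \in \Delta$, then $\alpha(P) = 0$}. Put $L = K(P)$ and regard $P$ as a point of $C(L)$. Since $b$ is a local coordinate at $P$, there are points $x \in U(L)$ arbitrarily close to $P$ at which $b(x)$ is a nonzero square. At such points $A(x) = 0$, so $\alpha(x) = 0$ by Proposition \ref{P5}a). The evaluation of a Brauer class is locally constant, and the assertion follows.

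Now let $\omega$ be any $\Delta$-differential, with residue $r$, and apply (\ref{residue}) to the norm form $\varphi = \langle 1,-a \rangle \otimes \langle 1,-h \rangle$ of $\alpha$. The terms are as follows.
\begin{itemize}
\item If $P \in \Delta'$ and $a(P)$ is not a square, then $h$ has odd order at $P$, and $\Res_P = \langle r_P, -r_P\,a(P) \rangle$.
\item At any other $P \in \Delta$, the second observation shows that $\varphi$ is hyperbolic over the completion, so $\Res_P = 0$. If such a point lies in $\Delta'$, its contribution to $\theta(\Delta',r)$ is zero as well.
\item At $x \in U$ the form $\varphi$ can be diagonalized with unit entries over the completion, and it reduces to the norm form $\varphi_x$ of $\alpha(x)$. So $\Res_x = 0$ if $\omega$ has even order at $x$, while $\Res_x = \lambda_x \varphi_x$ for some scalar $\lambda_x$ if the order is odd.
\end{itemize}
Hence
\begin{equation}\label{key}
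\theta(\Delta', r) + \sum_{x \in U, \ \operatorname{ord}_x \omega \text{ odd}} \Tr_{K(x)/K} (\lambda_x \varphi_x) = 0.
\end{equation}

To prove a), let $\overline{\ZZ}$ be the image of $\ZZ$ in $\Pic(C)$. It contains $2\Pic(C)$, so it has finite index. Every character of $\Pic(C)/\overline{\ZZ}$ is given by some $\alpha \in \Br(C)$, to which (\ref{key}) applies with $\Delta'$ empty. Taking Clifford invariants gives $[\alpha, \dv\omega + \Delta] = 0$. So the class of $\dv \omega + \Delta$ lies in $\overline{\ZZ}$, which is to say that some multiple of $\omega$ by a rational function is admissible.

To prove b), it is enough to find $\alpha$ of type $\Delta'$ with $[\alpha,\ZZ]=0$. For then, if $\omega$ is admissible, each $x$ in the sum (\ref{key}) is split, so that $\alpha(x) = 0$ and $\varphi_x$ is hyperbolic.

The constants lie in $H$. So (\ref{orth}) and the projection formula show that the element $\prod_{P \in \Delta'} N_{K(P)/K}\, a(P)$ has trivial Hilbert symbol with all of $K^\times$, and is therefore a square. Now the sequence
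\[ \Br(K(C)) \ra \bigoplus_{x \in C} H^1(K(x),\Q/\Z) \ra H^1(K,\Q/\Z), \]
given by residues and corestrictions, is exact. To see this, let $\overline C$ be the curve over $\overline K$ and $J$ its Jacobian. The second arrow is the degree map $H^2(K,\Div \overline C) \ra H^2(K,\Z)$. Since $H^2(K,J) = 0$ \cite[I.3.4]{Milne}, an element of its kernel dies in $H^2(K,\Pic \overline C)$, and so comes from $H^2(K, \overline K(C)^\times/\overline K^\times)$. It then lifts to $H^2(K,\overline K(C)^\times)$ because $H^3(K,\overline K^\times) = 0$. We conclude that there is a class $\alpha_0$ of type $\Delta'$.

If $\dv u \in \ZZ$, the reciprocity law for residues on a curve \cite[Prop. 2.2]{Rost}, applied to the cup product of $u$ and $\alpha_0$, gives
\[ [\alpha_0, \dv u] = \sum_{P \in \Delta'} \inv_{K(P)} (u(P),a(P)), \]
and this is zero by (\ref{orth}). So $\alpha_0$ defines a character of finite order of $\overline{\ZZ}$. Extend it to $\Pic(C)$, and let $\beta \in \Br(C)$ be the corresponding class. Then $\alpha = \alpha_0 - \beta$ is the class we want.

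\medskip\noindent
Case 2: $K = \R$. The locus $C(\R)$ is a finite, possibly empty, union of circles. Let $B$ be the set of $x \in U(\R)$ with $A(x) \neq 0$, so that $\ZZ$ consists of the divisors on $U$ with even multiplicity along $B$. Let $\Delta^-$ be the set of real points of $\Delta$ at which $a<0$. Near a point of $\Delta^-$ the set $B$ occupies exactly one side, and it stays away from the other real points of $\Delta$. Each component of $B$ is therefore either a whole circle or an open arc joining two distinct points of $\Delta^-$, and each point of $\Delta^-$ is an end of exactly one such arc.

We use a theorem of Witt \cite{Witt}: every distribution of signs on $C(\R)$ with finitely many changes of sign is that of a rational function. If there is no change of sign at a point of $\Delta$, we may multiply by a norm from $\mathbb C(C)$ to make the function a unit along $\Delta$.

For a), start with any $\Delta$-differential $\omega$, and let $\Sigma$ be the set of points of $B$ at which it has odd order. A circle contained in $B$ carries an even number of points of $\Sigma$, because a circle is orientable. Every other circle has split points, and by adding one of them to $\Sigma$ if necessary we make the number even there too. If $u$ is a unit along $\Delta$ and changes sign exactly at $\Sigma$, then $u\omega$ is admissible.

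For b), consider an arc of $B$ with ends $P$ and $Q$. Choose $u$, a unit along $\Delta$, which is negative on a slightly larger arc and positive elsewhere (away from its zeros and poles). Then $\dv u \in \ZZ$, so (\ref{orth}) shows that $\Delta'$ contains both or neither of $P$ and $Q$. An admissible differential keeps a constant sign along the oriented arc, so its residues at $P$ and $Q$ have opposite signs. The signature of $\theta(\Delta',r)$ is $2\sum_{P \in \Delta' \cap \Delta^-} \operatorname{sign}(r_P)$, and we have just shown that this sum cancels in pairs.

\section{The proofs of Theorem \ref{T1} and Theorem \ref{T3}}
\noindent
Let $k$, $C$, $A$ and $\Delta$ be as in Theorem \ref{T1}. Over the completion of $k(C)$ at a point of $\Delta$, the algebra $A$ contains a pure quaternion whose square is a unit. By weak approximation we can write $A = (a,b)$ with $a$ a unit along $\Delta$. Since $A$ ramifies there, $b$ has odd order at each point of $\Delta$, and multiplying $b$ by a square makes these orders $1$. So we are in the situation of Section 2, over $k$ and over each completion $k_v$. Write $G_v, H_v \subset (k[\Delta] \otimes k_v)^\times$ for the local objects.

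Fix a closed point $E \in U$. Choose a finite set $S_0$ of places, containing the archimedean ones, such that $C$ has a smooth projective model $\CC$ over the ring $\OO_{S_0}$ of $S_0$-integers, the closures $\overline\Delta$ and $\overline E$ are disjoint and \'etale over $\OO_{S_0}$, and $A$ extends to $\Br(\CC \setminus \overline\Delta)$. Put
\[ M_m = H^0(\CC, \Omega_{\CC/\OO_{S_0}}(\overline\Delta + 2m\overline E)). \]
The divisor $\overline E$ is ample, so for large $m$ the module $M_m$ is nonzero and the residue map $M_m \ra H^0(\overline\Delta,\OO)$ is surjective. By the zeros of an element of $M_m \otimes k_v$ we mean its zeros as a section of this line bundle. We have:
\begin{equation}\label{good}
\begin{gathered}
\text{if $v \notin S_0$ and $0 \neq \omega \in M_m \otimes \OO_v$ has unit residue,} \\
\text{then all the zeros of $\omega$ on $C_{k_v}$ are split.}
\end{gathered}
\end{equation}
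Indeed the closure of such a zero misses $\overline\Delta$, so the value of $A$ there comes from the Brauer group of the ring of integers of a local field, which is trivial. In particular $1 \in G_v$ for $v \notin S_0$.

\begin{lemma}\label{L7}
There is an element $r \in k[\Delta]^\times$ which lies in $G_v$ for every place $v$.
\end{lemma}

\noindent
Proof: Put $\Lambda = (\frac12\Z/\Z)^\Delta$. Define $\psi_v: (k[\Delta] \otimes k_v)^\times \ra \Lambda$ by
\[ \psi_v(u)_P = \sum_{w | v} \inv_w (u_w, a(P)), \]
where $w$ runs over the places of $k(P)$ above $v$. By Proposition \ref{P6}a) we can choose $r_v \in G_v$ for every $v$, with $r_v = 1$ for $v \notin S_0$. Put $\sigma = \sum_v \psi_v(r_v)$. We claim that $\sigma$ lies in the subgroup $\Lambda_0 = \sum_v \psi_v(H_v)$.

Every linear form on $\Lambda$ is the sum of the coordinates in some subset $\Delta' \subset \Delta$. Suppose that this form vanishes on $\Lambda_0$; we must show that it vanishes on $\sigma$. For every $v$, the set of points of $C_{k_v}$ above $\Delta'$ satisfies (\ref{orth}). Proposition \ref{P6}b) therefore gives $\theta(\Delta',r_v) = 0$ in $W(k_v)$. Consider the global class $\theta = \theta(\Delta',1) \in W(k)$. Its image in $W(k_v)$ is
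\[ \theta(\Delta',1) - \theta(\Delta',r_v) = \sum_{P \in \Delta'} \sum_{w|v} \Tr_{k(P)_w/k_v} \big( \langle 1, -r_{v,w} \rangle \otimes \langle 1, -a(P) \rangle \big). \]
This lies in $I^2k_v$, and the local invariant of its Clifford invariant is $\sum_{P \in \Delta'} \psi_v(r_v)_P$. The signed discriminant of $\theta$ is thus everywhere locally a square, so $\theta \in I^2k$. By the reciprocity law for $\Br(k)$,
\[ \sum_{P \in \Delta'} \sigma_P = \sum_v \inv_v c(\theta) = 0, \]
and the claim is proved.

Multiplying finitely many $r_v$ by elements of $H_v$, we may now assume $\sigma = 0$. For each $P \in \Delta$ the invariants $\inv_w(r_{v,w},a(P))$ then sum to zero, so they are the invariants of a class in $\Br(k(P))$. This class is split by $k(P)(\sqrt{a(P)})$, as one checks locally, so it has the form $(r_P, a(P))$. Put $r = (r_P)$. For each $v$ the quotient $r/r_v$ is a norm from $(k[\Delta] \otimes k_v)[y]/(y^2-a)$, and Proposition \ref{P5}b) gives $r \in G_v$.

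\medskip\noindent
We can now prove Theorem \ref{T1}. Take $r$ as in Lemma \ref{L7}, and let $S \supset S_0$ be a finite set of places outside which $r$ is a unit. By Tsen's theorem $A$ splits over $k'(C)$ for some finite Galois extension $k'/k$. Let $v_0 \notin S$ be a place which splits completely in $k'$. Then every closed point of $U_{k_{v_0}}$ is split.

Take $m$ large. By Proposition \ref{P5}c), for each $v \in S$ there is a nonzero $\omega_v \in M_m \otimes k_v$ with residue $r$ whose zeros are simple and split. Any section close enough to $\omega_v$ also has simple, split zeros, by the implicit function theorem and the local constancy of the evaluation of $A$.

Choose $\omega_0 \in M_m \otimes \OO_S$ with residue $r$, and let $N \subset M_m$ be the kernel of the residue map. By strong approximation, $N \otimes \OO_{S \cup \{v_0\}}$ is dense in $\prod_{v \in S} N \otimes k_v$. Approximating the elements $\omega_v - \omega_0$, we obtain $\omega \in M_m \otimes \OO_{S \cup \{v_0\}}$ which has residue $r$ and is as close as we please to $\omega_v$ for each $v \in S$.

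Let $x$ be a zero of $\omega$; it lies in $U$. The class $A(x) \in \Br(k(x))$ is trivial at the places above $S$ by our approximation, at those above $v_0$ by the choice of $v_0$, and at all others by (\ref{good}). So $A(x) = 0$. The divisor of the differential $\omega$ is its divisor of zeros minus $\Delta + 2mE$, and Theorem \ref{T1} is proved.

\medskip\noindent
To deduce Corollary \ref{C2}, let $A$ be the quaternion algebra attached to the generic fibre of $\pi$. By Theorem \ref{T1} some canonical divisor is an integer combination of split points, points of $\Delta$ and doubles of points. We check that each of these is the image of a zero-cycle. If $x$ is split, the generic fibre has a point over the completion of $k(C)$ at $x$, which specializes to a $k(x)$-point of $X$ above $x$. The curve $D$ maps to $X$ over $C$, so $2x = \rho_*\rho^*x$ lifts for every $x$. Finally let $P \in \Delta$. Over $C$, the surface $X$ is birational to the surface $s^2 - at^2 = b$. On the latter, the point $s=t=0$ above $P$ is regular and has residue field $k(P)$, so it is the centre of a valuation with residue field $k(P)$. The centre of this valuation on $X$ is a $k(P)$-point above $P$.

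\medskip\noindent
It remains to prove Theorem \ref{T3}. The index is a birational invariant of smooth varieties \cite[Prop. 6.8]{GLL}, so by \cite{Iskovskikh} we may assume that $X$ is a conic bundle over a curve of genus zero or a del Pezzo surface. In the first case the index divides $2$ by Corollary \ref{C2}. A del Pezzo surface of degree $d$ has zero-cycles of degrees $c_1^2 = d$ and $c_2 = 12-d$, so its index divides $6$ unless $d = 4$ or $8$. For $d = 4$ the index divides $2$ by the theorem of Creutz and Viray.

For $d=8$, either $X$ is the blow-up of $\mathbb P^2$ at a rational point, or it is the Weil restriction of a conic $Q$ over a quadratic \'etale algebra $l$. In the latter case choose a quadratic extension $k'/k$ such that, for every $v$ below a place at which $Q$ has no point, $k' \otimes k_v$ is a field not isomorphic to $l \otimes k_v$. Then $Q$ has points everywhere locally over $l \otimes k'$, so $X(k') = Q(l \otimes k')$ is nonempty. In all cases, then, the index divides $6$.

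The indices $1$, $2$ and $3$ are realized by $\mathbb P^2$, by the product of $\mathbb P^1$ with a pointless conic, and by a nontrivial Severi-Brauer surface. For $6$, take a cyclic extension of $k$ of degree six, and let $T$ be the two-dimensional torus on whose character group $\Z[\zeta_6]$ a generator of the Galois group acts as $\zeta_6$. At an unramified finite place with decomposition group of order $2$, the torus $T$ is the square of a quadratic norm one torus, and $H^1(k_v,T) = (\Z/2\Z)^2$. Where the decomposition group has order $3$, it is a cubic norm one torus, and $H^1(k_v,T) = \Z/3\Z$. There are infinitely many places of each kind, while the map $H^1(k,T) \ra \bigoplus_v H^1(k_v,T)$ has finite cokernel \cite[I.4.20]{Milne}. So some torsor under $T$ has order divisible by $6$. The order of a torsor divides its index, so any smooth compactification of this torsor has index $6$. Theorem \ref{T3} follows.

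\section{Some closing remarks}
\noindent
Corollary \ref{C2} is obvious when the canonical class is divisible by $2$ in $\Pic(C)$. Over a finite field this is always the case, by the function field analogue of Hecke's theorem on the different. Over a number field it fails already for a pointless conic, and Theorem \ref{T1} may be read as what survives of Hecke's theorem. The link between the parity of the canonical class and quadratic forms on a curve is not new; see in particular Parimala and Scharlau \cite{PS}. What makes (\ref{residue}) effective here is that every Brauer class which could give a local obstruction is itself a quaternion class, and so has a norm form.

\medskip\noindent
By Proposition \ref{P6}a), Theorem \ref{T1} and Corollary \ref{C2} also hold over local fields of characteristic zero. They fail over $\Q(t)$. The algebra $(2,t) \otimes (-1,-1)$ is a division algebra, because $(-1,-1)$ does not split over $\Q(\sqrt 2)$, and so the product of the two associated conics has index $4$.

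\medskip\noindent
Our method produces zero-cycles, and we do not claim that a conic bundle over a conic has a closed point of degree at most $2$. Nor do we know whether Corollary \ref{C4} holds without the hypothesis on the Kodaira dimension. The first case to consider is whether a K3 surface over a number field can have index divisible by $8$. Our proof ends with the Hasse principle for conics, and for K3 surfaces we have nothing to put in its place.

\end{document}
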